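\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amssymb,mathtools,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\SL}{{\rm SL}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\dmax}{d_{\max}}
\numberwithin{equation}{section}

\title{Optimal error rates for tensor normal models down to the existence threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We bound the error of the maximum likelihood estimate (MLE) for real and complex tensor normal models in terms of the number of observed entries minus the number of parameters.
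One consequence is that the MLE attains the minimax Fisher--Rao rate as soon as the entries outnumber the parameters by a factor $1+\eps$.
The constant $1$ is sharp, since below it the MLE is not almost surely unique.
Each Kronecker factor is also estimated at the optimal rate in operator norm, except in a family of essentially two-way models with boundedly many samples, where our bound is weaker.
The proofs combine a probabilistic form of the castling transform with concentration and first moment estimates.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Two basic questions about a maximum likelihood estimate (MLE) are how many samples make it exist uniquely, and how many make it accurate.
For tensor normal models the first question has an exact answer.
Following work on the matrix case~\cite{DKH,AKRS,DM}, it was found by Derksen, Makam and Walter~\cite{DMW}.
Roughly speaking, the MLE becomes unique when the number $n$ of observed entries passes the number of parameters.

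The second question has been answered only well above this threshold.
Consider $k$ factors of largest dimension $\dmax$.
Franks, Oliveira, Ramachandran and Walter~\cite{FORW} proved error bounds, free of assumptions on the true parameter, when $n\ge Ck^2\dmax^3$.
For $k=2$ they need $n\ge C\dmax^2$ up to logarithms; see also~\cite{Ram}.
The best result we know of is due to He and Cheng~\cite{HC}, who need $n\ge Ck^2\dmax^2$.
Here $C$ is a large unspecified constant, which makes the covariance along every mode of the whitened sample close to a scalar.
These results do not cover three samples of size $d\times d$, or one sample of size $d\times d\times\lfloor 0.9d^2\rfloor$, although the MLE is unique in both cases.

In this paper we give a quantitative form of the theorem of~\cite{DMW}, which shows that the two thresholds agree to leading order.

\subsection{Tensor normal models}
Let $\F=\R$ or $\C$.
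We observe $m$ independent centered Gaussian tensors $Y_1,\dots,Y_m\in\F^{d_1}\otimes\dots\otimes\F^{d_k}$, circularly symmetric if $\F=\C$.
Their concentration matrix is $\Psi=\Psi_1\otimes\dots\otimes\Psi_k$, where the $\Psi_a$ are arbitrary positive definite matrices.
An MLE $\hat\Psi$ maximizes $m\log\det\Psi-\sum_iY_i^\dag\Psi Y_i$ over all such products.
As in~\cite{DMW}, we call $(d_1,\dots,d_k;m)$ a \emph{datum} and put
\[
n=md_1\cdots d_k,\qquad \Delta=n-1-\sum_{a=1}^k(d_a^2-1).
\]
By~\cite{DMW}, the MLE is almost surely unique if $\Delta\ge2$, and it is not if $\Delta\le-2$ (see Lemma~\ref{lem:data}).

We write $\tau$ for the normalized trace and $\|X\|_r=\tau(|X|^r)^{1/r}$ for the normalized Schatten norms.
The operator norm is $\|X\|$ and the unnormalized Frobenius norm is $\|X\|_F$.
There is a unique way to write
\[
\Psi^{-1/2}\hat\Psi\Psi^{-1/2}=e^s\,e^{X_1}\otimes\dots\otimes e^{X_k}
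\]
with $s\in\R$ and $X_a$ Hermitian and traceless.
Then $\|X_a\|$ is the Thompson distance between the $a$-th factors of $\hat\Psi$ and $\Psi$, both scaled to determinant one.
The total error is
\[
\cE=\bigl\|\log(\Psi^{-1/2}\hat\Psi\Psi^{-1/2})\bigr\|_2=\Bigl(s^2+\sum_a\|X_a\|_2^2\Bigr)^{1/2}.
\]
Over $\R$, the Fisher--Rao distance between $\hat\Psi$ and $\Psi$ equals $\sqrt{d_1\cdots d_k/2}\;\cE$.
Throughout, $C$ and $c$ denote positive universal constants that may change from line to line.

\subsection{Main results on error rates}
Suppose $\Delta\ge2$.
A datum is \emph{reduced} if $2d_a^2\le n$ for all $a$.
If $2d_a^2>n$, the \emph{castling transform} replaces $d_a$ by the smaller number $n/d_a-d_a$, and repeating this leads to a reduced datum.
Delete the dimensions equal to one from that reduced datum and sort the rest increasingly.
We call the original datum \emph{thin} if the result has $k\ge2$ and $md_1\cdots d_{k-2}<m_0$.
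Here $m_0$ is a universal constant, fixed in Section~\ref{sec:wide}.
A datum is not thin if $m\ge m_0$.
Nor is it thin if $\Delta\ge m_0^2d^2$, where $d$ is its second largest dimension.

Let $\phi(x)=\log(1+x)\log(e+x)$.
This is of order $x$ for $x\le1$, and is at most $Cx$ for all $x\ge 0$.

\begin{theorem}\label{thm:main}
Let $\F=\R$ or $\C$, and suppose that $\Delta\ge2$.
For every $\Psi$, every index $a$ and every $t\ge1$, each of the following bounds holds with probability at least $1-2e^{-t}-Ce^{-c\sqrt\Delta}$.
\begin{enumerate}
\item For every datum, $\cE\le Ct\,\phi\bigl(\sqrt{(d_1^2+\dots+d_k^2)/\Delta}\,\bigr)$.
\item If the datum is not thin, $\|X_a\|\le Ct\,\phi(d_a/\sqrt\Delta)$.
\item If the datum is thin, $\|X_a\|\le Ct\,\bigl(\phi(d_a/\sqrt\Delta)+\log d_a\bigr)$.
\end{enumerate}
If at most two indices $b$ satisfy $2d_b^2>\Delta$, for instance if $k\le2$, then $\phi(x)$ can be replaced by $\log(1+x)$.
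\end{theorem}

The role of the sample size is thus played by $\Delta$ rather than $n$.
This reflects the true behavior of the MLE: by Proposition~\ref{prop:lower}, the rate $d_a/\sqrt\Delta$ cannot be improved for any factor with $d_a\ge2$ and $2d_a^2\le\Delta$.
The theorem gives the following threshold.

\begin{corollary}\label{cor:threshold}
Let all $d_a\ge2$, let $0<\eps\le1$, and suppose that
\[
md_1\cdots d_k\ge(1+\eps)(d_1^2+\dots+d_k^2).
\]
Then for $t\ge1$, each of the bounds
\[
\cE\le Ct\sqrt{\frac{d_1^2+\dots+d_k^2}{\eps n}}
\qquad\text{and, if the datum is not thin,}\qquad
\|X_a\|\le Ct\,\frac{d_a}{\sqrt{\eps n}}
\]
holds with probability at least $1-2e^{-t}-Ce^{-c\sqrt{\eps n}}$.
On the other hand, if $n<d_1^2+\dots+d_k^2-k$, then the MLE is not almost surely unique.
\end{corollary}

For fixed $\eps$ these are the minimax rates (Remark~\ref{rem:minimax}), with constants independent of $k$.
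In the range $n\ge Ck^2\dmax^2$ and over $\R$, He and Cheng~\cite{HC} bound $\cE$ by $C\sqrt k\,\dmax/\sqrt n$, and their proof already gives $\|X_a\|\le Cd_a/\sqrt n$.
The main gain here is the range of validity.
Both~\cite{FORW} and~\cite{HC} share the scalar $e^s$ equally among the factors.
In that convention one adds $|s|/k\le\cE/k$ to the error of each factor.

\begin{remark}\label{rem:short}
One would like part (2) of Theorem~\ref{thm:main} to hold for thin data as well.
We do not prove this.
For a thin reduced datum the total error is optimal, but our operator norm bound on the two largest factors loses a logarithm, and for the other factors we show only that the error is bounded.
We also make no claim that $\phi(x)$ is optimal for large $x$.
\end{remark}

\subsection{Main results on castling and reduced data}
As in~\cite{DMW}, the uniform statement is derived from a recursive one.

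\begin{theorem}\label{thm:recursive}
Suppose that $\Delta\ge2$ and $d_1\le\dots\le d_k$, and let $N=md_1\cdots d_{k-1}$.
\begin{enumerate}
\item If $d_k>N/2$, let $X'_a$ be the errors for the datum $(d_1,\dots,d_{k-1},N-d_k;m)$.
Then $(X_1,\dots,X_{k-1})$ and $(-X'_1,\dots,-X'_{k-1})$ have the same distribution.
\item If $d_k\le N/2$ and the datum is not thin, there is an event $\Omega$ of probability at least $1-Ce^{-c\sqrt n}$ such that, for all $a$ and $t\ge0$,
\[
\Pp\Bigl(\Omega\cap\Bigl\{\|X_a\|>C\,\frac{d_a+t\sqrt{d_a}}{\sqrt n}\Bigr\}\Bigr)\le4e^{-t^2}.
\]
\item If $d_k\le N/2$ and the datum is thin, there is an event $\Omega$ of probability at least $1-Ce^{-c\sqrt n}$ on which $|s|\le C$ and, for all $a$ and $j$, the $j$-th largest singular value of $X_a$ is at most $C\log(2d_a/j)$.
\end{enumerate}
\end{theorem}

Part (1) rests on Jacobi's identity for complementary minors.
An identity of this kind is used for matrix normal models in~\cite{DGM}.
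In part (2) we follow the scheme of He and Cheng~\cite{HC}: constrain the estimate to a ball, show that it is a Lipschitz and equivariant function of the data, and apply concentration.
We run this scheme on a Grassmannian after eliminating the largest factor exactly, so that this factor may be far from balanced.
The convexity estimate needed there is proved by a discrepancy argument in the spirit of Bilu and Linial~\cite{BL}.
Part (3) is not perturbative.
It uses a first moment bound that can be read as a quantitative form of the index criterion of~\cite{AVE}.
This is followed by a robust form of the dimension count for subrepresentations of quivers~\cite{Schofield}.
Expansion was earlier used to bound operator scalings in~\cite{KLR,FORW}.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} expresses the MLE through a random subspace and collects probabilistic tools.
Sections~\ref{sec:castling}, \ref{sec:wide} and~\ref{sec:thin} prove the three parts of Theorem~\ref{thm:recursive}.
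Section~\ref{sec:uniform} deduces Theorem~\ref{thm:main} and Corollary~\ref{cor:threshold}.
Section~\ref{sec:lower} contains the lower bounds.

\section{The likelihood and random subspaces}\label{sec:prelim}
By equivariance of the MLE, the law of $(s,X_1,\dots,X_k)$ does not depend on $\Psi$.
We therefore take $\Psi=I$, so that the sample $Y$ has $n$ independent standard Gaussian entries.
Let $\beta=\dim_\R\F$.
A matrix acting on one tensor factor is identified with its extension by the identity on the others.
This does not change its normalized norms.

\subsection{Eliminating one factor}
Single out any one index, which we label $k$.
Put $d=d_k$ and $N=n/d$, and assume $d<N$.
View $Y$ as an $N\times d$ matrix and write $Y=VW^{1/2}$ with $W=Y^\dag Y$.
The matrix $V$ is uniform on the Stiefel manifold $\{V^\dag V=I_d\}$ and is independent of the Wishart matrix $W$.
Define
\[
\cP=\{P_1\otimes\dots\otimes P_{k-1}\otimes I_m\mid P_a\succ0,\ \det P_a=1\},\qquad
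F_V(P)=\tfrac1d\log\det(V^\dag PV).
\]
This profile likelihood is well known; see~\cite{DKH,AMR}.

\begin{lemma}\label{lem:profile}
Suppose the MLE is unique.
Then $P=e^{X_1}\otimes\dots\otimes e^{X_{k-1}}\otimes I_m$ is the unique minimizer of $F_V$ on $\cP$, and
\begin{equation}\label{eq:last}
e^{-s-X_k}=\bigl(\tfrac1NW^{1/2}V^\dag PVW^{1/2}\bigr)^T.
\end{equation}
The $N\times d$ flattening of the tensor $Z=\hat\Psi^{1/2}Y$ satisfies $Z^\dag Z=NI_d$.
Moreover,
\begin{equation}\label{eq:L1}
\|s+X_k\|_1\le\|\log(W/N)\|+\tfrac Nd\|\log P\|_1.
\end{equation}
\end{lemma}
\begin{proof}
If the last factor is $Q$ and the others form $P\in\cP$, the log-likelihood is $N\log\det Q-\tr(Y^\dag PYQ^T)$.
It is maximized by $Q^T=N(Y^\dag PY)^{-1}$, with value $-nF_V(P)$ plus a term independent of $P$.
This gives all claims but the last.
For~\eqref{eq:L1} we use two standard facts.
First, the ordered eigenvalues of $\log(W^{1/2}BW^{1/2}/N)$ and of $\log B$ differ by at most $\|\log(W/N)\|$, for any $B\succ0$.
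Second, Cauchy interlacing gives
\begin{equation}\label{eq:interlace}
\tr f(V^\dag PV)\le\tr f(P)\qquad\text{for every monotone }f\ge0.
\end{equation}
Apply this to the positive and negative parts of $\log$.
\end{proof}

\subsection{Wishart matrices}
For an event $\Omega$ and a random variable $A$, let
\[
\|A\|_\Omega=\sup_{r\ge2}r^{-1}\bigl(\E|A|^r1_\Omega\bigr)^{1/r}.
\]
Up to constants, $\|A\|_\Omega\le b$ is equivalent to $\Pp(\Omega\cap\{|A|>tb\})\le2e^{-t}$ for all $t\ge1$.
This seminorm also satisfies $\|(\sum_aA_a^2)^{1/2}\|_\Omega^2\le\sum_a\|A_a\|_\Omega^2$, by Minkowski's inequality.

\begin{lemma}\label{lem:wishart}
Let $d<N$.
\begin{enumerate}
\item With probability at least $1-2e^{-N}$ we have $\|W\|\le CN$.
\item For every event $\Omega$, the random variable $A=\|\log(W/N)\|$ satisfies $\|A\|_\Omega\le C\log\frac{2N}{N-d}$.
\item If $d\le N/2$, there is an event of probability at least $1-Ce^{-cN}$ on which $A\le C$.
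For $t\ge0$, the part of this event where $A>C(\sqrt d+t)/\sqrt N$ has probability at most $2e^{-t^2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\delta=(\sqrt d+t)/\sqrt N$.
Then $\|W/N-I\|\le C(\delta+\delta^2)$ with probability at least $1-2e^{-t^2}$; see \cite[Theorem~4.6.1]{Ver}, whose proof applies to both fields.

For the smallest eigenvalue we recall a standard computation~\cite{CD}.
Put $\nu=\beta(N-d+1)/2$.
The eigenvalues of $\beta W/2$ have density proportional to $\prod_i\lambda_i^{\nu-1}e^{-\lambda_i}\prod_{i<j}|\lambda_i-\lambda_j|^\beta$.
Bounding $\lambda_i-\lambda_{\min}$ by $\lambda_i$ and using Selberg's integral gives
\[
\Pp(\lambda_{\min}\le x)\le\frac{x^\nu\,\Gamma(\beta/2)\,\Gamma(\nu+\beta d/2)}{\Gamma(\nu+1)\,\Gamma(\nu+\beta/2)\,\Gamma(\beta d/2)}\le\Bigl(\frac{CNx}{\nu^2}\Bigr)^\nu.
\]
So $W/N$ has an eigenvalue below $\theta^2(N-d+1)^2/N^2$ with probability at most $(C\theta)^{N-d+1}$.
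All three parts follow from these two tail bounds.
For (3), take $\theta$ to be a small constant, and use that $\log$ is Lipschitz on compact subintervals of $(0,\infty)$.
\end{proof}

\subsection{Concentration}
Let $N\ge3$.
If $f$ is an $L$-Lipschitz real function on the Stiefel manifold with the Frobenius metric, then
\begin{equation}\label{eq:conc}
\Pp(|f-\E f|>r)\le2e^{-cNr^2/L^2}.
\end{equation}
This follows from the same bound on ${\rm SO}(N)$ and ${\rm SU}(N)$ \cite[Theorem~5.17]{Meckes}.
The next lemma is a variant of the localization step in~\cite{HC}.

\begin{lemma}\label{lem:equiv}
Let the isometry group of $\F^p$ act on the Stiefel manifold by measure-preserving isometries, and let $\cG$ be an invariant closed set.
Let $X$ be an $L$-Lipschitz map from $\cG$ to the traceless Hermitian $p\times p$ matrices, in the Frobenius metrics, such that $X(u\cdot V)=uX(V)u^\dag$.
Then for $t\ge0$,
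\[
\Pp\bigl(V\in\cG,\ \|X(V)\|>CL(\sqrt p+t)/\sqrt N\bigr)\le2e^{-t^2}.
\]
\end{lemma}
\begin{proof}
For a unit vector $z$, put $f_z(V)=\inf_{V'\in\cG}\bigl(z^\dag X(V')z+L\|V-V'\|_F\bigr)$.
This function is $L$-Lipschitz and equals $z^\dag X(V)z$ on $\cG$.
Since $f_{uz}(u\cdot V)=f_z(V)$, its mean $b$ does not depend on $z$.
Take a $1/4$-net of the unit sphere with at most $9^{2p}$ points, and let $r=CL(\sqrt p+t)/\sqrt N$.
By~\eqref{eq:conc}, with probability at least $1-2e^{-t^2}$ we have $|f_z-b|\le r$ throughout the net.
If moreover $V\in\cG$, then $\|X(V)-bI\|\le2r$.
As $X(V)$ is traceless, $|b|\le2r$, and hence $\|X(V)\|\le4r$.
\end{proof}

We will also use nets of projections.
For $0<\theta<1$, a volume argument gives a $\theta$-net, in operator norm, of the orthonormal $r$-frames in $\F^p$ with at most $(3/\theta)^{\beta rp}$ elements.
Hence there are at most that many projections of rank $r$ such that every orthogonal projection of rank $r$ is within Frobenius distance $2\theta\sqrt r$ of one of them.

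\section{Castling transforms}\label{sec:castling}
We first record what we need from~\cite{DMW}.
By Theorems~1.1 and~1.4 there, the MLE is almost surely unique if and only if the action of $\prod_a\SL_{d_a}$ on the sample space is generically stable.
By Theorem~1.5 there, this property is preserved by castling transforms.
It holds for all reduced data other than $(2,d,d;1)$ and $(d,d;2)$, up to dimensions equal to one.

\begin{lemma}\label{lem:data}
If $\Delta\ge2$, then $n>d_a^2$ and $n\ge3d_ad_b$ for all $a\ne b$.
Castling transforms preserve $\Delta$, and the MLE is almost surely unique.
If $\Delta\le-2$, the MLE is not almost surely unique.
\end{lemma}
\begin{proof}
We have $\Delta\le n-d_a^2$.
If the integer $n/(d_ad_b)$ is at most $2$, then $\Delta\le1-(d_a-d_b)^2$.
This gives the two inequalities.
A castling transform at $a$ preserves $n-d_a^2=d_a(n/d_a-d_a)$, hence $\Delta$.
The two exceptional families have $\Delta=-2$ and $\Delta=1$, so $\Delta\ge2$ implies uniqueness.
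Finally, a finite generic stabilizer forces $\sum_a(d_a^2-1)\le n$, that is, $\Delta\ge-1$.
\end{proof}

In particular at most one index has $2d_a^2>n$, so the reduction procedure involves no choices.
If a thin reduced datum has second largest dimension $p$, then $\Delta<n\le m_0^2p^2$.
Since reduction only decreases dimensions, this justifies the criterion for not being thin given in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:recursive}, part (1)]
Let $Y'=V'W'^{1/2}$ be a sample for the smaller datum, viewed as an $N\times(N-d_k)$ matrix.
Let $V$ be a uniformly random orthonormal basis of the orthogonal complement of the range of $V'$.
Let $W$ be an independent Wishart matrix.
Then $Y=VW^{1/2}$ is a sample for the larger datum.
The matrix $(V\ V')$ is unitary, so Jacobi's identity gives
\[
\det(V^\dag PV)=\det(P)\det(V'^\dag P^{-1}V')=\det(V'^\dag P^{-1}V')\qquad(P\in\cP).
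\]
By Lemma~\ref{lem:profile}, $X_a=-X_a'$ almost surely for all $a<k$.
\end{proof}

To follow the remaining factor through many transforms, we need a measure of size that is not multiplied by a constant at each step.
For Hermitian $X$ and $K>0$, define
\[
\sigma_K(X)=K\log\tau(e^{X/K})+K\log\tau(e^{-X/K}),\qquad\sigma_0(X)=\lambda_{\max}(X)-\lambda_{\min}(X).
\]
For $K\ge0$, this is unchanged by negation, transposition and adding scalars, and $0\le\sigma_K(X)\le2\|X\|$.
It is additive over matrices that act on different tensor factors.
If $X$ is traceless, both terms of $\sigma_K$ are nonnegative by Jensen's inequality, so $\tau(e^{|X|/K})\le2e^{\sigma_K(X)/K}$.
For traceless $X$ of size $d$ and all $K\ge0$, it follows that
\begin{equation}\label{eq:sigma}
\|X\|\le\sigma_K(X)+K\log d,\qquad\|X\|_2\le C(\sigma_K(X)+K).
\end{equation}

\begin{lemma}\label{lem:step}
If $d_k>N/2$, then $\sigma_K(X_k)\le\sum_{a<k}\sigma_K(X_a)+2K\log2+2\|\log(W/N)\|$.
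\end{lemma}
\begin{proof}
By~\eqref{eq:last}, $\sigma_K(X_k)\le\sigma_K(\log V^\dag PV)+2\|\log(W/N)\|$.
Apply~\eqref{eq:interlace} with $f(\lambda)=\lambda^{\pm1/K}$, and use $N/d_k<2$.
The case $K=0$ follows by taking the limit.
\end{proof}

\section{Reduced data that are not thin}\label{sec:wide}
In this section we prove part (2) of Theorem~\ref{thm:recursive}.
We may delete dimensions equal to one.
If at most one dimension remains, the claim follows from Lemma~\ref{lem:wishart}.
So assume $k\ge2$ and $d_1\ge2$, and put $d=d_k$ and $\mu=md_1\cdots d_{k-2}\ge m_0$.
Then
\begin{equation}\label{eq:sizes}
d\le N/2,\qquad n\ge\mu d_{k-1}^2,\qquad k\le2+\log_2\mu,\qquad N\ge\max(\mu,\sqrt n).
\end{equation}
We choose $m_0$ large enough for the estimates in this section.

\subsection{Infinitesimal stability of a random subspace}
\begin{lemma}\label{lem:disc}
Let $B$ be a sesquilinear form on a pair of complex matrix algebras.
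Suppose that $|B(S,T)|\le\delta\min(u,v)^{3/4}\max(u,v)^{1/4}$ for all orthogonal projections $S,T$, where $u=\tau(S)$ and $v=\tau(T)$.
Then $|B(\alpha,\alpha')|\le128\,\delta\|\alpha\|_2\|\alpha'\|_2$ for all $\alpha,\alpha'$.
\end{lemma}
\begin{proof}
Split each argument into four positive semidefinite parts.
It then suffices to treat $\alpha,\alpha'\succeq0$, with the constant $8$.
Let $h(x,y)=\min(x,y)^{-1/4}\max(x,y)^{-3/4}$.
This function is decreasing in each variable, so $|B(S,T)|\le\delta\int_0^u\int_0^vh$.
Write $\alpha=\int_0^\infty1(\alpha>\lambda)\,d\lambda$, and likewise for $\alpha'$.
Let $f,f'$ be the decreasing step functions on $(0,1)$ that list their eigenvalues.
Then
\[
|B(\alpha,\alpha')|\le\delta\iint f(x)f'(y)h(x,y)\,dx\,dy.
\]
The kernel $h$ is homogeneous of degree $-1$ and $\int_0^\infty h(1,y)y^{-1/2}dy=8$.
By the Hilbert--Schur inequality \cite[Theorem~319]{HLP}, it has norm at most $8$ on $L^2$.
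\end{proof}

Let $\mathfrak g$ be the space of sums $\eta=\sum_{a<k}\eta_a$, where $\eta_a$ is a traceless complex matrix acting on the $a$-th factor of $\C^N$.
Note that $\|\eta\|_2^2=\sum_a\|\eta_a\|_2^2$.
Put $\Pi=VV^\dag$, and let $\cG$ be the set of $V$ such that
\begin{equation}\label{eq:good}
\|\eta V\|_F^2\le2d\|\eta\|_2^2\quad\text{and}\quad\|(I-\Pi)\eta V\|_F^2\ge\tfrac d4\|\eta\|_2^2\qquad\text{for all }\eta\in\mathfrak g.
\end{equation}

\begin{lemma}\label{lem:good}
We have $\Pp(\cG)\ge1-Ce^{-c\sqrt n}$.
\end{lemma}
\begin{proof}
For $R=I$ or $R=I-\Pi$, put
\[
B(\alpha,\alpha')=d^{-1}\tr(V^\dag\alpha^\dag R\alpha'V),\qquad Q(\alpha)=B(\alpha,\alpha)^{1/2},\qquad B_0=B-\E B.
\]

\emph{Step 1: expectations.}
We have $\E Q(\alpha)^2\le\|\alpha\|_2^2$, with equality if $R=I$.
Now let $R=I-\Pi$, let $\eta\in\mathfrak g$, and let $v,v'$ be a uniformly random orthonormal pair in $\F^N$.
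Since $\eta$ is traceless, the formula for fourth moments on the sphere gives $\E|v^\dag\eta v|^2\le2\|\eta\|_2^2/N$.
Hence
\[
\E Q(\eta)^2=(N-d)\,\E|v'^\dag\eta v|^2=\tfrac{N-d}{N-1}\bigl(\|\eta\|_2^2-\E|v^\dag\eta v|^2\bigr)\ge0.4\|\eta\|_2^2.
\]
So it suffices to show that $|B_0(\eta,\eta)|\le0.1\|\eta\|_2^2$ on $\mathfrak g$, for both choices of $R$.

If $\|\alpha\|\le2$, then $Q(\alpha)$ is a $6/\sqrt d$-Lipschitz function of $V$.
By~\eqref{eq:conc},
\begin{equation}\label{eq:Q}
\Pp(|Q(\alpha)-\E Q(\alpha)|>r)\le2e^{-cnr^2}.
\end{equation}

\emph{Step 2: marginals.}
Let $\rho_a$ be the partial trace of $\Pi/d$ onto the factor $a<k$.
For a unit vector $z\in\C^{d_a}$ and $R=I$, we have $z^\dag\rho_az=Q(zz^\dag)^2$, which has mean $1/d_a$.
Apply~\eqref{eq:Q} with $r=0.1/\sqrt{d_a}$ on a $1/10$-net of the sphere.
This gives $\|\rho_a\|\le2/d_a$ except with probability $2\cdot21^{2d_a}e^{-cn/d_a}$.
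By~\eqref{eq:sizes}, we may assume that this bound holds for all $a<k$.
Then, by Cauchy--Schwarz,
\begin{equation}\label{eq:crude}
|B_0(\alpha,\alpha')|\le3\|\alpha\|_2\|\alpha'\|_2\qquad\text{if each of $\alpha,\alpha'$ acts on a single factor}.
\end{equation}

Let $S$ and $T$ be nonzero complex orthogonal projections acting on factors $a$ and $b$, possibly equal.
Let $u$ and $v$ be their normalized traces.
We claim that
\begin{equation}\label{eq:min}
|B_0(S,T)|\le6\min(u,v).
\end{equation}
Indeed, $\tr(S\Pi T\Pi)/d$ lies between $0$ and $\min(\tr S\Pi,\tr T\Pi)/d\le2\min(u,v)$.
Also $|\tr(ST\Pi)|/d\le2\min(u,v)$.
For $a\ne b$ this holds because $ST$ is a projection below both $S$ and $T$.
For $a=b$ it holds because the trace norm of $ST$ on $\C^{d_a}$ is at most the smaller rank.
The expectations of these two terms are each at most $\min(u,v)$ in absolute value.
This proves~\eqref{eq:min}.

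\emph{Step 3: discrepancy.}
Let $\theta=\mu^{-1/4}$ and $w=\max(u,v)\ge1/d_{k-1}$.
Fix $S$ and $T$, and let $\alpha=S+\omega T$ with $\omega^4=1$.
Then $\E Q(\alpha)\le2\sqrt w$, and the variance of $Q(\alpha)$ is at most $C/n\le\theta w$.
By~\eqref{eq:Q} with $r=\theta\sqrt w$, we get $|B_0(\alpha,\alpha)|\le6\theta w$ except with probability $2e^{-c\theta^2nw}$.
By polarization, $|B_0(S,T)|\le6\theta w$ except with four times this probability.

For given ranks, let $S$ and $T$ run over the nets from Section~\ref{sec:prelim} with parameter $\theta$.
There are at most $(3/\theta)^{4wd_{k-1}^2}$ pairs.
By~\eqref{eq:sizes}, $\theta^2nw$ is at least $\sqrt\mu\,wd_{k-1}^2$ and at least $\sqrt n$.
There are at most $n^2$ choices of $a$, $b$ and the ranks.
So for $m_0$ large, the bound holds on all the nets with probability at least $1-Ce^{-c\sqrt n}$.
Passing from a net to arbitrary projections costs at most $12\theta\sqrt{uv}$, by~\eqref{eq:crude}.
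Thus $|B_0(S,T)|\le18\theta\max(u,v)$ for all $S$ and $T$.

Together with~\eqref{eq:min}, this verifies the hypothesis of Lemma~\ref{lem:disc} with $\delta=C\theta^{1/4}$, for each pair $a,b$.
Therefore
\[
|B_0(\eta,\eta)|\le C\theta^{1/4}\Bigl(\sum_a\|\eta_a\|_2\Bigr)^2\le Ck\mu^{-1/16}\|\eta\|_2^2.
\]
Since $k\le2+\log_2\mu$, this is at most $0.1\|\eta\|_2^2$ for $m_0$ large.
\end{proof}

\subsection{The constrained estimate}
Let $\cB\subset\cP$ be the compact set where $\|\log P_a\|\le1/k$ for all $a<k$.
For $P,P'\in\cP$, put
\[
\xi=\log(P^{-1/2}P'P^{-1/2})\in\mathfrak g,\qquad g_t=e^{t\xi/2}P^{1/2},\qquad P(t)=g_t^\dag g_t\quad(0\le t\le1).
\]
This is the geodesic from $P$ to $P'$.
It stays in $\cB$ if its endpoints do, by monotonicity of the weighted geometric mean of matrices.
Let $\Pi_t$ be the orthogonal projection onto the range of $g_tV$.
Differentiation gives
\begin{equation}\label{eq:derivs}
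\tfrac{d}{dt}F_V(P(t))=d^{-1}\tr(\Pi_t\xi),\qquad\tfrac{d^2}{dt^2}F_V(P(t))=d^{-1}\|(I-\Pi_t)\xi\Pi_t\|_F^2\ge0.
\end{equation}

\begin{lemma}\label{lem:lip}
For $V\in\cG$, the function $F_V$ has a unique minimizer $P=P_V$ on $\cB$.
In the Frobenius metrics, the map $V\mapsto\log P_a$ is $C\sqrt{d_a/d}$-Lipschitz on $\cG$, and the map $V\mapsto\log(V^\dag PV)$ is $C$-Lipschitz on $\cG$.
\end{lemma}
\begin{proof}
Let $P,P'\in\cB$, so that $\|g_t^{\pm1}\|\le e^{1/2}$.
The matrix $\eta=P^{-1/2}\xi P^{1/2}$ lies in $\mathfrak g$.
It satisfies $\xi g_t=g_t\eta$ and $e^{-1}\|\xi\|_2\le\|\eta\|_2\le e\|\xi\|_2$.
Since $(I-\Pi)g_t^{-1}\Pi_t=0$, we have
\[
(I-\Pi)\eta V=(I-\Pi)g_t^{-1}(I-\Pi_t)\xi\Pi_t\,g_tV.
\]
So for $V\in\cG$, the second derivative in~\eqref{eq:derivs} is at least $c\|\xi\|_2^2$.
This gives uniqueness.
The columns of $V_t=g_tV(V^\dag P(t)V)^{-1/2}$ are an orthonormal basis of the range of $\Pi_t$.
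Hence
\[
\|\xi\Pi_t\|_F=\|\xi V_t\|_F\le e\|\eta V\|_F\le C\sqrt d\,\|\xi\|_2.
\]

Now let $V,V'\in\cG$ have minimizers $P,P'$, and define $\Pi_t'$ from $V'$ and the same $g_t$.
As $\Pi_t$ and $\Pi'_t$ have equal rank and $(I-\Pi_t')g_tV'=0$,
\[
\|\Pi_t-\Pi_t'\|_F=\sqrt2\,\|(I-\Pi_t')V_t\|_F\le\sqrt2\,e\|V-V'\|_F.
\]
Let $f(t)=F_V(P(t))$ and $\tilde f(t)=F_{V'}(P(t))$.
Minimality gives $f'(0)\ge0\ge\tilde f'(1)$.
Using $\Pi_1-\Pi_1'=\Pi_1(\Pi_1-\Pi_1')+(\Pi_1-\Pi_1')\Pi_1'$, we get
\[
c\|\xi\|_2^2\le f'(1)-\tilde f'(1)\le d^{-1}\|\Pi_1-\Pi_1'\|_F\bigl(\|\xi\Pi_1\|_F+\|\xi\Pi_1'\|_F\bigr)\le Cd^{-1/2}\|V-V'\|_F\|\xi\|_2.
\]
So $\|\xi\|_2\le C\|V-V'\|_F/\sqrt d$.
The derivative of $P(t)$ is $g_t^\dag\xi g_t=P(t)\eta$, and similarly in each factor.
Integrating, we obtain
\[
\|P_a-P_a'\|_F\le C\sqrt{d_a}\,\|\xi\|_2,\qquad\|V^\dag(P-P')V\|_F\le e\|\eta V\|_F\le C\sqrt d\,\|\xi\|_2.
\]
Also $\|V^\dag P'V-V'^\dag P'V'\|_F\le2e\|V-V'\|_F$.
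Finally, $\log$ is Lipschitz in Frobenius norm on Hermitian matrices with spectrum in $[1/e,e]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:recursive}, part (2)]
The set $\cG$ is invariant under isometries $u$ of each factor $a<k$, and under $V\mapsto Vu^\dag$.
The two maps in Lemma~\ref{lem:lip} are equivariant for the respective actions.
Recall that $dN=n$.
By Lemma~\ref{lem:equiv}, for $a<k$,
\begin{equation}\label{eq:Pa}
\Pp\bigl(V\in\cG,\ \|\log P_a\|>C(d_a+t\sqrt{d_a})/\sqrt n\bigr)\le2e^{-t^2}.
\end{equation}
The same holds for $a=k$ with the traceless part of $\log(V^\dag PV)$ in place of $\log P_a$.
For $a<k$ and $t^2=\sqrt n$, the threshold in~\eqref{eq:Pa} is at most $C\mu^{-1/4}<1/k$.

Let $\Omega$ be the event that $V\in\cG$, that $P_V$ lies in the interior of $\cB$, and that the event of Lemma~\ref{lem:wishart}(3) occurs.
We have shown that $\Pp(\Omega)\ge1-Ce^{-c\sqrt n}$.
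On $\Omega$, the point $P_V$ is a local minimizer of $F_V$ on $\cP$, hence a global one by~\eqref{eq:derivs}.
So $X_a=\log P_a$ for $a<k$, and~\eqref{eq:Pa} is the claim for these factors.
By~\eqref{eq:last},
\[
\|X_k\|\le\sigma_0(X_k)\le2\|\log(W/N)\|+\sigma_0(\log V^\dag PV).
\]
The claim for $a=k$ now follows from Lemma~\ref{lem:wishart}(3).
\end{proof}

We also record a bound on $s=-\tau(\log(W/N))-F_V(P)$.
On $\Omega$, convexity and~\eqref{eq:good} give $0=F_V(I)\ge F_V(P)\ge d^{-1}\tr(V^\dag(\log P)V)\ge-\sqrt2\,\|\log P\|_2$.
Therefore
\begin{equation}\label{eq:s}
|s|\le\|\log(W/N)\|+\sqrt2\,\Bigl(\sum_{a<k}\|X_a\|_2^2\Bigr)^{1/2}.
\end{equation}

\section{Thin reduced data}\label{sec:thin}
In this section we prove part (3) of Theorem~\ref{thm:recursive}.
Delete dimensions equal to one, and put $p=d_{k-1}$, $q=d_k$ and $\mu=md_1\cdots d_{k-2}<m_0$.
We view $Y$ as a tensor in $\F^\mu\otimes\F^p\otimes\F^q$.
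By Lemma~\ref{lem:data} we have $\mu\ge3$, so
\begin{equation}\label{eq:pq}
p^2\le n/3,\qquad q^2\le n/2.
\end{equation}
Constants may now depend on the universal constant $m_0$, and we may assume that $n$ is large.
By Lemma~\ref{lem:wishart}, there is an event $\Omega_0$ of probability at least $1-Ce^{-c\sqrt n}$ on which the following hold:
\begin{itemize}
\item $\|Y\|_F^2\le2n$ and $\|\log(W/N)\|\le C$;
\item the flattenings of $Y$ along $\F^p$ and $\F^q$ have squared operator norms at most $Cn/p$ and $Cn/q$.
\end{itemize}

\subsection{A first moment bound}
\begin{lemma}\label{lem:first}
With probability at least $1-Ce^{-c\sqrt n}$, we have $|s|\le C$ and $\|X_a\|_1\le C$ for all $a$.
\end{lemma}
\begin{proof}
Let $G=\SL_\mu(\F)\times\SL_p(\F)\times\SL_q(\F)$.
For $g\in G$, let $x,y,z$ be the decreasing vectors of logarithms of the singular values of its three components.
We regard them as independent centered random variables, by choosing a uniform coordinate of each, and write $\|\cdot\|_1$ for the mean absolute value.
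For a random variable $A$, let $\gamma(A)=\|A-A'\|_1$, where $A'$ is an independent copy.
For independent centered $A$ and $B$,
\[
\|A+B\|_1\ge\tfrac12(\gamma(A)+\gamma(B)),\qquad\gamma(A+B)\ge\gamma(A)\ge\|A\|_1.
\]
The last two inequalities follow from Jensen's inequality.
For the first, the two sides differ by $\int(u-v)^2$, where $u$ and $v$ are the distribution functions of $A$ and $-B$.
It follows that
\begin{equation}\label{eq:energy}
\|x+y+z\|_1\ge\tfrac12\gamma(z)+\tfrac12\gamma(x+y)\ge\tfrac12\gamma(z)+\tfrac5{12}\gamma(y)+\tfrac1{12}\gamma(x).
\end{equation}

We normalize Haar measure on $G$ so that its image in the coordinates $(x,y,z)$ is $J(x)J(y)J(z)\,dx\,dy\,dz$.
Here $J(y)=\prod_{j<j'}\sinh^\beta(y_j-y_{j'})$, and $dy=dy_1\cdots dy_{p-1}$; see \cite[Ch.~I, Theorem~5.8]{Helgason}.
Note that $J(y)\le\exp(\beta p^2\gamma(y)/2)$, and similarly for $x$ and $z$.
A Gaussian integral gives
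\[
\E\,e^{-\beta\|gY\|_F^2/2}=\prod_{i,j,l}\bigl(1+e^{2(x_i+y_j+z_l)}\bigr)^{-\beta/2}\le\exp\bigl(-\tfrac{\beta n}2\|x+y+z\|_1\bigr).
\]
Put $r(g)=\|x\|_1+\|y\|_1$.
By~\eqref{eq:pq} and~\eqref{eq:energy}, for $n\ge24\mu^2$,
\begin{equation}\label{eq:annealed}
J(x)J(y)J(z)\;\E\,e^{-\beta\|gY\|_F^2/2}\le e^{-nr(g)/48}.
\end{equation}

Let $\hat g\in G$ be the element that acts on the sample as $e^{-s/2}\hat\Psi^{1/2}$.
Comparing the likelihoods of $\hat\Psi$ and $e^sI$ shows that $\|\hat gY\|_F\le\|Y\|_F$.
On $\Omega_0$, inequality~\eqref{eq:L1} and $N/q\le\mu$ give
\begin{equation}\label{eq:z}
|s|+\|z(\hat g)\|_1\le C(1+r(\hat g)).
\end{equation}
By Jensen's inequality, $\|X_a\|_1\le2r(\hat g)$ for $a<k$.
So it suffices to bound $r(\hat g)$.

Let $\mathcal N\subset G$ be the set of elements whose components have all singular values in $[1/e,e]$.
Its measure is at least $e^{-Cn}$.
To see this, restrict $y_1,\dots,y_{p-1}$ to within $1/(4p^2)$ of the points $(p+1-2j)/(2p)$.
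Then $y_j-y_{j'}\ge(j'-j)/(2p)$ for $j<j'$, so $J(y)\ge e^{-Cp^2}$ on a set of volume at least $e^{-Cp^2}$.
Do the same for $x$ and $z$.

Let $R\ge1$ be an integer, and suppose that $\Omega_0$ occurs and $r(\hat g)\ge R+2$.
Multiplication by an element of $\mathcal N$ moves each coordinate of $x,y,z$ by at most $1$.
By~\eqref{eq:z}, the set $\mathcal N\hat g$ is therefore contained in
\[
\mathcal A=\{g\in G\mid r(g)\ge R,\ \|z\|_1\le C_1r(g)\},
\]
for a constant $C_1$ independent of $R$.
Also $\|gY\|_F^2\le2e^6n$ on $\mathcal N\hat g$.
As $G$ is unimodular, we conclude that $\int_{\mathcal A}e^{-\beta\|gY\|_F^2/2}dg\ge e^{-Cn}$.

The part of $\mathcal A$ with $r(g)\le j+1$ has Lebesgue volume at most $(Cnj)^{\mu+p+q}\le(Cj)^{Cn}$ in the coordinates $(x,y,z)$.
By Markov's inequality and~\eqref{eq:annealed}, the event we supposed has probability at most
\[
e^{Cn}\sum_{j\ge R}(Cj)^{Cn}e^{-nj/48}.
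\]
This is at most $e^{-n}$ when $R$ is a large enough constant.
\end{proof}

\subsection{Expansion and level sets}
\begin{lemma}\label{lem:expand}
With probability at least $1-Ce^{-c\sqrt n}$, the following holds.
For all orthogonal projections $S$ on $\F^p$ and $T$ on $\F^q$ with $u=\tau(S)\le1/20$ and $v=\tau(T)\le1.1u$,
\[
\|(I\otimes S\otimes(I-T))Y\|_F^2\ge cnu.
\]
The same holds with the roles of $\F^p$ and $\F^q$ exchanged.
\end{lemma}
\begin{proof}
Fix the ranks, with $u>0$, and take the nets from Section~\ref{sec:prelim} with a small parameter $\theta$.
By~\eqref{eq:pq}, both $p^2+1.1q^2$ and $q^2+1.1p^2$ are at most $0.89n$.
So in either version of the lemma, the nets contain at most $(3/\theta)^{0.89\beta nu}$ pairs.
On $\Omega_0$, replacing $S$ and $T$ by net points changes $\|(I\otimes S\otimes(I-T))Y\|_F$ by at most
\[
2\theta\sqrt{up}\,\sqrt{Cn/p}+2\theta\sqrt{vq}\,\sqrt{Cn/q}\le C_2\theta\sqrt{nu}.
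\]
For fixed $S$ and $T$, the projected tensor is a standard Gaussian vector of real dimension $\beta nu(1-v)$.
This dimension lies between $0.94\beta nu$ and $\beta nu$.
So its norm is at most $(C_2+1)\theta\sqrt{nu}$ with probability at most $(C\theta)^{0.94\beta nu}$.
For a small constant $\theta$, the union bound over the nets is at most $e^{-nu}\le e^{-\sqrt n}$.
Outside this event the claim holds on $\Omega_0$ with $c=\theta^2$.
There are at most $2n$ choices of ranks in each version.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:recursive}, part (3)]
Let $\Omega$ be the intersection of $\Omega_0$ with the events of Lemmas~\ref{lem:first} and~\ref{lem:expand}.
For $a\le k-2$ we have $d_a<m_0$, so $\|X_a\|\le C$ on $\Omega$.
It remains to treat the last two factors.

Choose orthonormal eigenbases of $X_{k-1}/2$ and $X_k/2$, with eigenvalues $y_j$ and $z_l$.
Let $Y_{jl},Z_{jl}\in\F^\mu$ be the components of $Y$ and $Z=\hat\Psi^{1/2}Y$ in these bases.
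Since $s$ and the first $k-2$ factors are bounded,
\[
c\,e^{y_j+z_l}\|Y_{jl}\|\le\|Z_{jl}\|\le C\,e^{y_j+z_l}\|Y_{jl}\|.
\]
Lemma~\ref{lem:profile}, applied to each of the last two indices, gives $\sum_l\|Z_{jl}\|^2=n/p$ and $\sum_j\|Z_{jl}\|^2=n/q$.
On $\Omega_0$, the corresponding sums for $Y$ are at most $Cn/p$ and $Cn/q$.

Let $S_\lambda=\{j\mid y_j>\lambda\}$ and $T_\lambda=\{l\mid z_l<-\lambda\}$.
Put $u(\lambda)=|S_\lambda|/p$ and $v(\lambda)=|T_\lambda|/q$, and let $\kappa$ be a large constant.
By Lemma~\ref{lem:first}, $u(\lambda)\le1/20$ for $\lambda\ge C$.
If $j\in S_{\lambda+\kappa}$ and $l\notin T_\lambda$, then $y_j+z_l>\kappa$.
Hence
\[
\sum_{j\in S_{\lambda+\kappa},\ l\notin T_\lambda}\|Y_{jl}\|^2\le Ce^{-2\kappa}nu(\lambda+\kappa).
\]
For $\kappa$ large, Lemma~\ref{lem:expand} forces $v(\lambda)\ge1.1\,u(\lambda+\kappa)$ for all $\lambda\ge C$.

If instead $j\notin S_{\lambda-\kappa}$ and $l\in T_\lambda$, then $y_j+z_l<-\kappa$.
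Hence
\[
nv(\lambda)=\sum_{l\in T_\lambda}\sum_j\|Z_{jl}\|^2\le nu(\lambda-\kappa)+Ce^{-2\kappa}nv(\lambda).
\]
For $\kappa$ large, this gives $v(\lambda)\le1.05\,u(\lambda-\kappa)$.

Thus $u(\lambda+\kappa)\le\frac{1.05}{1.1}u(\lambda-\kappa)$ for $\lambda\ge C$.
It follows that $u(\lambda)$ and $v(\lambda)$ are at most $Ce^{-c\lambda}$ for $\lambda\ge0$.
Exchanging the two factors gives the same bound for the upper tail of the $z_l$ and the lower tail of the $y_j$.
So for $a\in\{k-1,k\}$, at most $Cd_ae^{-c\lambda}$ eigenvalues of $X_a$ exceed $\lambda$ in absolute value.
This is the claim.
\end{proof}

\section{A uniform bound}\label{sec:uniform}
We now read the reduction of a datum backwards.
For $0\le j\le J$, let the $j$-th datum have dimensions $d_a^{(j)}$ and $n_j$ entries.
Datum $0$ is reduced, datum $J$ is the given one, and step $j$ increases the dimension with index $i_j$.
Note that $i_j\ne i_{j-1}$ and $n_0>\Delta$.
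Put $\rho_j=n_j/n_{j-1}>1$ and $\ell_a^{(j)}=\log(d_a^{(j)}/d_a^{(0)})$, so that $\sum_a\ell_a^{(j)}=\log(n_j/n_0)$.

\begin{lemma}\label{lem:chain}
Let $j\ge1$ and $i=i_j$.
Then
\[
\ell_i^{(j)}\ge\sum_{a\ne i}\ell_a^{(j)},\qquad 1<\frac{n_j}{n_0}\le\frac{2(d_i^{(j)})^2}\Delta,\qquad j\le1+\log\frac{n_j}{n_0}.
\]
Moreover, $\rho_j>7/2$ if $j\ge2$.
\end{lemma}
\begin{proof}
Let $N=n_j/d_i^{(j)}$.
Since datum $0$ is reduced,
\[
2d_i^{(j)}>N=\frac{n_0}{d_i^{(0)}}\exp\Bigl(\sum_{a\ne i}\ell_a^{(j)}\Bigr)\ge2d_i^{(0)}\exp\Bigl(\sum_{a\ne i}\ell_a^{(j)}\Bigr).
\]
This gives the first inequality.
The second follows from $n_j<2(d_i^{(j)})^2$.
Now let $j\ge2$, and let $d$ and $d'$ be the dimensions with indices $i_j$ and $i_{j-1}$ in datum $j-1$.
By Lemma~\ref{lem:data}, $n_{j-1}=\mu'dd'$ with $\mu'\ge3$.
Since $2d'^2>n_{j-1}$, we have $d'/d>\mu'/2$.
Hence $\rho_j=\mu'd'/d-1>7/2$.
This also implies the third inequality.
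\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $x_a=d_a/\sqrt\Delta$ and $x=(\sum_ax_a^2)^{1/2}$.
Construct samples for all $J+1$ data on one probability space, using the coupling of Section~\ref{sec:castling} at each step.
Let $\Omega$ be the event that Theorem~\ref{thm:recursive} provides for datum $0$.
Its complement has probability at most $Ce^{-c\sqrt\Delta}$.
So it suffices to prove each bound, without the factor $t$, for the seminorm $\|\cdot\|_\Omega$.

\emph{Factors that are never castled.}
For such a factor, $X_a=\pm X_a^{(0)}$.
If the datum is not thin, part (2) of Theorem~\ref{thm:recursive} bounds its error by $Cd_a/\sqrt{n_0}\le C\min(x_a,1)\le C\log(1+x_a)$.
If the datum is thin, part (3) bounds it by $C\log d_a$.

\emph{The total error when $J=0$.}
If the datum is not thin, then~\eqref{eq:s}, Lemma~\ref{lem:wishart}(3) and Theorem~\ref{thm:recursive}(2) give $\|\cE\|_\Omega\le C(\sum_ad_a^2/n)^{1/2}$.
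By~\eqref{eq:sizes}, this is at most $C\min(x,1)$.
If the datum is thin, then $\cE\le C$ on $\Omega$ by Theorem~\ref{thm:recursive}(3), while $x\ge m_0^{-1/2}$.

\emph{Factors that are castled.}
Take $K=0$ if the datum is not thin.
If it is thin, take $K$ to be a constant large enough that $\sigma_K(X_a^{(0)})\le C$ on $\Omega$.
Such a constant exists by Theorem~\ref{thm:recursive}(3).
Put $A_a^{(j)}=\|\sigma_K(X_a^{(j)})\|_\Omega$.
In both cases $\sum_aA_a^{(0)}\le C$, by~\eqref{eq:sizes} in the first case and because at most $2+\log_2m_0$ dimensions exceed one in the second.

Step $j$ changes only the $A_i$ with $i=i_j$.
At this step $N/(N-d_i^{(j)})=1+\rho_j$, so Lemmas~\ref{lem:step} and~\ref{lem:wishart}(2) give
\begin{equation}\label{eq:rec}
A_i^{(j)}\le\sum_{a\ne i}A_a^{(j-1)}+C\log(2\rho_j).
\end{equation}
We claim that there are numbers $b_a\ge0$ with $\sum_ab_a\le C$, and a constant $C_3$, such that
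\begin{equation}\label{eq:claim}
A_a^{(j)}\le b_a+C_3\,j\,\ell_a^{(j)}\qquad\text{for all $a$ and all $j\ge1$}.
\end{equation}
For $j=1$, take $b_a=A_a^{(0)}$ for $a\ne i_1$, and let $b_{i_1}$ be a large constant.
For $j\ge2$, Lemma~\ref{lem:chain} gives $\ell_i^{(j)}\ge\log\rho_j\ge1$.
By~\eqref{eq:rec}, induction and Lemma~\ref{lem:chain},
\[
A_i^{(j)}\le\sum_ab_a+C_3(j-1)\sum_{a\ne i}\ell_a^{(j)}+C\log(2\rho_j)\le C_3(j-1)\ell_i^{(j)}+C\ell_i^{(j)}.
\]
The last constant does not depend on $C_3$, so this proves~\eqref{eq:claim}.

Suppose that the index $a$ is castled, for the last time at step $j$.
By Lemma~\ref{lem:chain}, $x_a^2>1/2$, and both $j$ and $\ell_a^{(j)}$ are at most $1+\log(2x_a^2)$.
So $A_a^{(J)}=A_a^{(j)}\le C\phi(x_a)$.
With~\eqref{eq:sigma}, this completes the proof of parts (2) and (3).

\emph{The total error when $J\ge1$.}
Now $x^2>1/2$.
Summing~\eqref{eq:claim} over $a$ gives $\sum_aA_a^{(J)}\le C+C_3J\log(n/n_0)\le C\phi(x)$.
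By~\eqref{eq:sigma} and the additivity of $\sigma_K$,
\[
\Bigl\|\sum_aX_a\Bigr\|_2\le C\Bigl(K+\sum_a\sigma_K(X_a)\Bigr).
\]
Applying~\eqref{eq:L1} to the index $i_J$ gives $|s|\le\|\log(W/N)\|+2\|\sum_aX_a\|_2$.
The first term has seminorm at most $C\log(2\rho_J)\le C\log(1+x)$.
This proves part (1).

Finally, suppose that at most two indices satisfy $2d_b^2>\Delta$.
Only these can be castled, so $i_j$ alternates between them.
Then~\eqref{eq:rec} reads $A_{i_j}^{(j)}\le A_{i_{j-1}}^{(j-1)}+C\log(2\rho_j)$ for $j\ge2$, with a larger $C$.
Summing gives $A_{i_j}^{(j)}\le C(1+\log(n_j/n_0))$.
Using this in place of~\eqref{eq:claim} replaces $\phi(x)$ by $\log(1+x)$ throughout.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
We have $\Delta=n-\sum_ad_a^2+k-1\ge\eps n/2$.
Also $\Delta\ge2$: this is clear for $k\ge2$, and $\Delta=d_1(m-d_1)$ for $k=1$.
Now apply Theorem~\ref{thm:main} and $\phi(x)\le Cx$.
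The last assertion is the case $\Delta\le-2$ of Lemma~\ref{lem:data}.
\end{proof}

\section{Sharpness of the rates}\label{sec:lower}
\begin{proposition}\label{prop:lower}
Suppose that $d_a\ge2$ and $2d_a^2\le\Delta$.
Then $\|X_a\|\ge cd_a/\sqrt\Delta$ with probability at least $1/12$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:chain}, the index $a$ is never castled.
So by Theorem~\ref{thm:recursive}(1) we may assume that the datum is reduced.
The squares of its two largest dimensions are then at most $n/2$ and $n/3$.
The others are at most $n^{2/3}$, and at most $\log_2n$ of them exceed one.
Hence $\Delta\ge n/6-n^{2/3}\log_2n$.
Together with $\Delta\ge2$, this gives $n\le C\Delta$.

Apply~\eqref{eq:last} to the index $a$, with $d=d_a$ and $N=n/d$.
Up to a scalar, $e^{-X_a}$ has the same eigenvalues as $B^{1/2}WB^{1/2}$, where $B=V^\dag PV$ is independent of $W$.
Condition on $B$.
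By the invariance of the law of $W$, we may take $B$ diagonal.
Then $B^{1/2}WB^{1/2}$ and $W$ have the same correlation matrix $R$, with entries $R_{ij}=W_{ij}/\sqrt{W_{ii}W_{jj}}$.
The former matrix has condition number at most $e^{2\|X_a\|}$, so $\|R-I\|\le e^{2\|X_a\|}-1$.

On the other hand, $\|R-I\|^2\ge A:=\sum_{j\ge2}|R_{1j}|^2$.
Since $\E|R_{1j}|^2=1/N$ and $\E|R_{1j}|^4\le3/N^2$, we have $\E A=(d-1)/N$ and $\E A^2\le3(\E A)^2$.
By the Paley--Zygmund inequality, $A\ge(d-1)/(2N)\ge d^2/(4n)$ with probability at least $1/12$.
On this event $\|X_a\|\ge\frac12\log(1+d/(2\sqrt n))\ge cd/\sqrt\Delta$.
\end{proof}

\begin{remark}\label{rem:minimax}
For fixed $\eps$, no estimator improves on the rates in Corollary~\ref{cor:threshold}.
Over $\R$, it is shown in \cite[Section~8]{HC} that any estimator of the $a$-th factor has error at least $c\min(1,d_a/\sqrt n)$ with probability at least $1/2$.
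This holds in both $\|\cdot\|$ and $\|\cdot\|_2$, even when the other factors are known.
The proof uses Fano's inequality, so the bound holds on average over a finite prior on the $a$-th factor, and it carries over to $\C$.
Now take the product of these priors.
Since $\cE^2\ge\sum_a\|X_a\|_2^2$, every estimator with values in the model has worst-case risk $\E\,\cE^2\ge c\sum_ad_a^2/n$ under the hypotheses of Corollary~\ref{cor:threshold}.
\end{remark}

The first open case of the question in Remark~\ref{rem:short} is the datum $(d,d;3)$.
There, Theorem~\ref{thm:recursive} shows that for each fixed $r<\infty$, the norms $\|X_1\|_r$ and $\|X_2\|_r$ stay bounded with high probability as $d\to\infty$.
We do not know whether the operator norms do.

\begin{thebibliography}{99}
\bibitem{AKRS} C.~Am\'endola, K.~Kohn, P.~Reichenbach and A.~Seigal, \emph{Invariant theory and scaling algorithms for maximum likelihood estimation}, arXiv:2003.13662.
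\bibitem{AVE} E.~M. Andreev, E.~B. Vinberg and A.~G. Elashvili, \emph{Orbits of greatest dimension in semi-simple linear Lie groups}, Funct. Anal. Appl. 1 (1967).
\bibitem{AMR} C.~Auderset, C.~Mazza and E.~Ruh, \emph{Grassmannian estimation}, arXiv:0809.3697.
\bibitem{BL} Y.~Bilu and N.~Linial, \emph{Lifts, discrepancy and nearly optimal spectral gap}, Combinatorica 26 (2006).
\bibitem{CD} Z.~Chen and J.~Dongarra, \emph{Condition numbers of Gaussian random matrices}, SIAM J. Matrix Anal. Appl. 27 (2005).
\bibitem{DM} H.~Derksen and V.~Makam, \emph{Maximum likelihood estimation for matrix normal models via quiver representations}, arXiv:2007.10206.
\bibitem{DMW} H.~Derksen, V.~Makam and M.~Walter, \emph{Maximum likelihood estimation for tensor normal models via castling transforms}, arXiv:2011.03849.
\bibitem{DGM} M.~Drton, A.~Grosdos and A.~McCormack, \emph{Rational maximum likelihood estimators of Kronecker covariance matrices}, arXiv:2401.08280.
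\bibitem{DKH} M.~Drton, S.~Kuriki and P.~Hoff, \emph{Existence and uniqueness of the Kronecker covariance MLE}, arXiv:2003.06024.
\bibitem{FORW} C.~Franks, R.~Oliveira, A.~Ramachandran and M.~Walter, \emph{Near optimal sample complexity for matrix and tensor normal models via geodesic convexity}, Ann. Statist. 54 (2026), 93--119.
\bibitem{HLP} G.~H. Hardy, J.~E. Littlewood and G.~P\'olya, \emph{Inequalities}, 2nd ed., Cambridge University Press, 1952.
\bibitem{HC} H.~He and G.~Cheng, \emph{Tensor-normal maximum likelihood estimation at the operator-norm sample threshold}, arXiv:2608.10488.
\bibitem{Helgason} S.~Helgason, \emph{Groups and geometric analysis}, Academic Press, 1984.
\bibitem{KLR} T.~C. Kwok, L.~C. Lau and A.~Ramachandran, \emph{Spectral analysis of matrix scaling and operator scaling}, arXiv:1904.03213.
\bibitem{Meckes} E.~Meckes, \emph{The random matrix theory of the classical compact groups}, Cambridge University Press, 2019.
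\bibitem{Ram} A.~Ramachandran, \emph{Geodesic convex analysis of group scaling for the Paulsen problem and the tensor normal model}, PhD thesis, University of Waterloo, 2021.
\bibitem{Schofield} A.~Schofield, \emph{General representations of quivers}, Proc. London Math. Soc. 65 (1992).
\bibitem{Ver} R.~Vershynin, \emph{High-dimensional probability}, Cambridge University Press, 2018.
\end{thebibliography}
\end{document}
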